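\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\der}{\mathfrak{d}}
\newcommand{\pol}{\mathfrak{pol}}
\newcommand{\QC}{\mathsf{QCoh}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\MC}{\mathsf{MC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\colim}{\mathrm{colim}}
\newcommand{\Spec}{\mathbf{Spec}\,}
\newcommand{\Art}{\mathbf{Art}}
\newcommand{\dAff}{\mathbf{dAff}}
\newcommand{\DR}{\mathbf{DR}}
\newcommand{\uB}{\underline{B}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill$\Box$\medskip}

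\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}\newtheorem{rmk}[thm]{Remark}}
\newtheorem{thmi}{Main results}

\begin{document}

\title{\textbf{Shifted Poisson structures and\\ the classification of monoidal deformations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Calaque, Pantev, To\"en, Vaqui\'e and Vezzosi quantize a shifted Poisson structure on a derived Artin stack $X$ to a monoidal deformation of the category of complexes on $X$. We prove the converse. If $X$ is a quasi-separated $1$-stack with affine stabilizers and $n\geq1$, then quantization is an equivalence from the Maurer--Cartan space of shifted polyvectors to the space of all $\EE_n$-monoidal deformations of $\QC(X)$, over any Artinian dg base. For perfect stacks this also classifies the formal deformations of $\Perf(X)$. The statement fails for $n=0$, for non-affine stabilizers, and for general $2$-stacks.
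\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The paper \cite{cptvv} defines $n$-shifted Poisson structures on a derived Artin stack $X$ and, for $n\neq0$, attaches to each of them an $\EE_{|n|}$-monoidal deformation of $\Perf(X)$. Its classical model, Kontsevich's theorem \cite{ko}, gives more than existence: every star product comes from a formal Poisson structure, which is unique up to gauge equivalence. Here we prove the shifted analogue of this stronger statement. It involves the dg-Lie algebra of shifted polyvectors of positive weight,
$$
\pol(X,n)\simeq\prod_{p\geq1}\Hom_X\big(\Sym^p(\LL_X[n+1]),\OO_X\big)[n+1].
$$

\begin{thmi}
Let $X$ be a quasi-separated derived Artin $1$-stack with affine stabilizers, locally almost of finite presentation over a field $k$ of characteristic $0$. Let $n\geq1$, and fix a formality equivalence for $\EE_{n+1}$.
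\begin{enumerate}
\item For every Artinian cdga $R=k\oplus\m$, quantization is a natural equivalence from the Maurer--Cartan space $\MC(\pol(X,n)\otimes\m)$ to the space of all presentable $\EE_n$-monoidal deformations of $\QC(X)$ over $R$.
\item If $X$ is quasi-compact and $\QC(X)=\mathsf{Ind}\,\Perf(X)$, then the space of formal $\EE_n$-monoidal deformations of $\Perf(X)$ is $\MC(\hbar\,\pol(X,n)[\![\hbar]\!])$. The parameter $\hbar$ may have any even degree $\leq0$.
\item Statement 1 becomes false if one allows $n=0$, or non-affine stabilizers, or arbitrary $2$-stacks.
\end{enumerate}
\end{thmi}

The cotangent complex need not be perfect, so singular classical stacks are allowed. When it is perfect, we show that the bracket of $\pol(X,n)$ is the one of \cite{cptvv}. An $n$-shifted Poisson structure $\pi=\sum_{p\geq2}\pi_p$ then gives the Maurer--Cartan element $\sum\hbar^{p-1}\pi_p$. So does a $(-n)$-shifted one, with $\hbar$ in degree $-2n$. A general Maurer--Cartan element also has a component of weight $1$, which deforms the stack itself. Thus every monoidal deformation is the quantization of a unique Poisson deformation of $X$, and quantization also identifies all automorphisms and higher homotopies.

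A classification of this kind is predicted by To\"en's higher formality conjecture \cite[\S5]{toicm}. Its prototypes are the theorems of Drinfeld \cite{dr} and of Etingof and Kazhdan \cite{ek}. Calaque and Willwacher \cite{cw} prove higher formality for commutative algebras and derived schemes, and we use their theorem. To\"en \cite{tobr} approaches stacks through operations on spaces of branes; as pointed out in \cite{cw}, the bracket obtained there is not compared with the Schouten bracket. The closest work to ours is that of Chen \cite{ch}. It shows that compactly generated $\EE_n$-monoidal deformations are approximated by the formal moduli problem of the $\EE_n$-center, and that the approximation is exact for $BG$ with $G$ reductive. For more general quotients it leaves open whether Maurer--Cartan elements give actual, uncurved, deformations. Iwanari \cite{iw1,iw2} relates deformations of categories with complete t-structures to Hochschild complexes. For $n=0$, Pridham \cite{pr2} constructs curved quantizations. Our contribution is to identify the whole deformation functor, with no condition on the deformations, with the Maurer--Cartan functor of the Schouten bracket.

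There are three obstacles. First, the bracket lives on local algebras of Chevalley--Eilenberg type. Their filtration is needed to recover complexes on $X$, but a Poisson bracket does not preserve it. We compensate by placing $\m$ in a large filtration weight. (A parameter of positive weight is also used in \cite{fgk}.) Second, a $p$-vector can lower the filtration by $p$, and when $\OO_X$ is unbounded a single deformation can involve all $p$. Combining the Hodge filtration with the Postnikov filtration gives a bound independent of $p$. Third, an abstract deformation of $\QC(X)$ comes with no local description. We therefore compare only high loop spaces of the two deformation functors. These are computed by bar constructions, and a gluing argument shows that they suffice.

\medskip
\noindent\textbf{Description of the paper.}
Section 1 proves the gluing statement. Section 2 constructs the filtered charts and computes their modules and polyvectors. Section 3 defines the quantization map, proves that it is an equivalence (Theorem \ref{main}), treats perfect complexes (Corollary \ref{perf}) and gives the counterexamples (Proposition \ref{sharp}). The Appendix compares our bracket with that of \cite{cptvv}. Our quantization map follows the recipe of \cite[\S3.5]{cptvv}, namely to apply formality and pass to modules. It is constructed independently and is formal in the parameter; see Remark \ref{poly}.

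\medskip
\noindent\textbf{Further directions.}
We prove no positive result for higher stacks. Our counterexample leaves open the case of higher stacks with affine $\pi_1$ and unipotent higher homotopy groups, such as the stack of perfect complexes.

\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $k$ is a field of characteristic $0$ and $n\geq1$. Categories are $\infty$-categories, and constructions are derived unless a strict model is named. $\Hom$ is a mapping complex and $\Map$ a mapping space. A \emph{monomorphism} of spaces is an inclusion of connected components.
\item $\pi_i=H^{-i}$. An object is \emph{$r$-connective} if $\pi_i=0$ for $i<r$, and \emph{$r$-truncated} if $\pi_i=0$ for $i>r$. A \emph{finite extension} of some objects is an object with a finite filtration whose layers are among them.
\item $\dAff$ is the category of derived affine schemes almost of finite presentation over $k$. Except in \S\ref{examples}, $X$ is as in Main results 1. We write $I\subset\dAff/X$ for the full subcategory of smooth maps $U\to X$. Smooth descent gives $X\simeq\colim_IU$, and the t-structure on $\QC(X)$ is left and right complete (see \cite[Ch.~3, \S\S1.4--1.5]{gr}).
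\item $\Art$ is the ordinary category of finite-dimensional, non-positively graded cdgas $R=k\oplus\m$ with $\m$ a nilpotent dg ideal.
\item We fix an equivalence of unital dg operads $\EE_{n+1}\simeq\PP_{n+1}$ which is the identity on homology \cite{ta,fw}. It commutes with the maps to $\pi_0$, the commutative operad.
\end{itemize}

\section{Deformations of monoidal categories}

In this section we show that a map from a Maurer--Cartan functor to the deformation functor of $\QC(X)$ can be tested on iterated loop spaces. The use of left completeness is in the spirit of \cite{iw1}, but we do not assume that the deformations carry t-structures.

\subsection{The deformation functor}

\begin{df}
For $R\in\Art$, let $\Def_n(X)(R)$ be the space of $\EE_n$-algebras $\D$ in $R$-linear presentable stable categories, equipped with a $k$-linear $\EE_n$-monoidal equivalence $\D\otimes_Rk\simeq\QC(X)$.
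\end{df}

For an $R$-algebra $R'$, the category $\D_{R'}=\D\otimes_RR'$ consists of the $R'$-modules in $\D$ \cite[4.8.4.6]{ha}. Let $i^*:\D\to\D_k$ be the reduction functor and $i_*$ its right adjoint. A composition series of $R$ exhibits every $M\in\D$ as a finite extension of objects $i_*i^*M[s]$ with $s\geq0$. In particular $i^*$ is conservative. We call $M$ \emph{connective} if $i^*M$ is connective.

\begin{lem}\label{nak}
\begin{enumerate}
\item An $R$-linear colimit-preserving functor which becomes an equivalence over $k$ is an equivalence.
\item Let $\D\in\Def_n(X)(R)$ and let $N\in\QC(X)$ be $r$-connective. Then the fiber of $i^*i_*N\to N$ is $(r+1)$-connective. Hence $\D$ is generated under colimits and shifts by connective objects.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The functor commutes with $i^*$ and $i_*$. So it preserves the complexes $\Hom(M,i_*N)=\Hom(i^*M,N)$, and its image contains all objects $i_*N$. These generate both categories under finite extensions.

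(2) Let $K=k\otimes_Rk$, with its two $R$-algebra maps $a,b:k\to K$. Then $i^*i_*N=b_*a^*N$. Put $N_j=\tau_{\geq j}K\otimes_Ka^*N\in\D_K$, so that the fiber in question is $b_*N_1$. The object $a_*N_j=\tau_{\geq j}K\otimes_kN$ is $(r+j)$-connective, so $\lim_ja_*N_j=0$ by left completeness. The functor $a_*$ is conservative and preserves limits, hence $\lim_jN_j=0$. Therefore
$$b_*N_1\simeq\lim_j\,b_*(N_1/N_j).$$
Now $K$ acts on $\pi_jK$ through the multiplication $K\to k$, which is a retraction of both $a$ and $b$. So the layers of this tower are $\pi_jK\otimes_kN[j]$ for $j\geq1$, and left completeness shows that its limit is $(r+1)$-connective. Finally, the objects $i_*N$ with $N$ connective are connective, and they generate $\D$.
\end{proof}

\subsection{Gluing}

\begin{prop}\label{mono}
Let $R\simeq R_0\times_{R_{01}}R_1$ be a homotopy cartesian square in $\Art$ in which both maps to $R_{01}$ are surjective on $\pi_0$. Then
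$$\Def_n(X)(R)\longrightarrow\Def_n(X)(R_0)\times_{\Def_n(X)(R_{01})}\Def_n(X)(R_1)$$
is a monomorphism.
\end{prop}
\begin{proof}
Let $\D'$ be a deformation over $R$, and consider
$$F:\D'\longrightarrow\mathcal E=\D'_{R_0}\times_{\D'_{R_{01}}}\D'_{R_1}.$$
Its right adjoint is $G(M_0,M_1)=M_0\times_{M_{01}}M_1$, and the unit is an equivalence. So $F$ is fully faithful. We claim that its image contains every $P\in\mathcal E$ whose reduction $N\in\QC(X)$ is connective.

The fibers of $R_1\to R_{01}$ and $R_0\to k$ are connective and of finite length. Hence the fiber of $GP\to M_0\to i_*N$ is a finite extension of objects $i_*N[s]$ with $s\geq0$. By Lemma \ref{nak}(2), $GP$ is connective. So the cofiber $P'$ of $FGP\to P$ has a connective reduction $N'$, and $GP'=0$. The same description, applied to $P'$, shows that $i_*N'$ is a finite extension of objects $i_*N'[s]$ with $s\geq1$. If $N'$ is $r$-connective, Lemma \ref{nak}(2) then shows that $i^*i_*N'$, and hence $N'$, is $(r+1)$-connective. So $N'=0$ and $P'=0$, which proves the claim.

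Let $\D$ be another deformation over $R$. It is generated by connective objects, so every $R$-linear $\EE_n$-monoidal functor $\D\to\mathcal E$ over $\QC(X)$ factors uniquely through $F$. By Lemma \ref{nak}(1), all functors over $\QC(X)$ between deformations are equivalences. Thus the map of the statement is an equivalence on path spaces.
\end{proof}

\begin{cor}\label{crit}
Let $\mathfrak g$ be a dg-Lie algebra, and let $q_R:\MC(\mathfrak g\otimes\m)\to\Def_n(X)(R)$ be natural in $R\in\Art$. Suppose that, for some $d$, the map $\Omega^dq_{k\oplus k[j]}$ is an equivalence for all $j\geq0$. Then $q_R$ is an equivalence for all $R$.
\end{cor}
\begin{proof}
Let $F$ be the source and $G$ the target. Both invert quasi-isomorphisms and are contractible at $k$. If $R\neq k$, choose a dg ideal $J\simeq k[j]$ with $\m J=0$. The cone $R'$ of $J\to R$ is quasi-isomorphic to $R/J$. It surjects onto $k\oplus k[j+1]$, and $R=R'\times_{k\oplus k[j+1]}k$. The functor $F$ preserves this pullback, and Proposition \ref{mono} applies to $G$.

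Applying this $d$ times to the algebras $k\oplus k[j]$ gives
$$F(k\oplus k[j])\longrightarrow G(k\oplus k[j])\hookrightarrow\Omega^dG(k\oplus k[j+d]).$$
The composite is an equivalence by hypothesis and the second map is a monomorphism, so the first map is an equivalence. For general $R$, induction on $\dim R$ shows that the composite
$$F(R)\longrightarrow G(R)\hookrightarrow G(R')\times_{G(k\oplus k[j+1])}G(k)$$
is an equivalence, and we conclude in the same way.
\end{proof}

\section{Filtered charts}

We now present $X$ by a diagram of filtered commutative algebras. The starting point is the relative de Rham algebra of a smooth chart, as in Pridham's treatment of Artin stacks \cite{pr1}.

\subsection{Constant modules}

Let $\V$ be the category of complete, decreasingly filtered complexes, with the completed tensor product. It is equivalent to the category of graded mixed complexes \cite[\S3.2]{ra}. The functor $\gr$ is conservative and symmetric monoidal, and it preserves limits and colimits. The \emph{weights} of $V$ are the integers $w$ with $\gr^wV\neq0$. Unfiltered complexes are placed in weight $0$. We set $F^w(V\tw c)=F^{w-c}V$, so that there are natural maps $V\to V\tw1$. We write $|V|=\colim_cF^{-c}V$; this is the Tate realization of \cite{cptvv}. For $P$ unfiltered,
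\begin{equation}\label{pure}
\Hom(V,P\tw w)\simeq\Hom(|V|/F^{w+1}V,P),
\end{equation}
and the same holds for modules over an unfiltered algebra.

Let $\V^+\subset\V$ consist of the objects of weights $\geq0$ with each $\gr^w$ $w$-connective. Equivalently, $F^w$ is $w$-connective for all $w\geq0$. A filtration with the latter property is automatically complete. So $\V^+$ is stable under extensions, colimits and tensor products. No completion is needed to form them, and $|-|$ commutes with them.

\begin{df}
Let $A$ be an $\EE_{n+1}$-algebra in $\V$ of weights $\geq0$, with $\gr^0A$ connective. A left $A$-module $M$ in $\V$ is \emph{constant} if $\gr A\otimes_{\gr^0A}\gr^0M\to\gr M$ is an equivalence. We write $Q(A)\subset\Mod_A$ for the full subcategory of constant modules with $\gr^0M$ connective. For a diagram of such algebras we put $Q(A)=\lim_jQ(A_j)$.
\end{df}

This is the connective analogue of the category of perfect modules of \cite[\S2.2]{cptvv}. Since $Q(A)=\Mod_A\times_{\Mod_{\gr A}}(\Mod_{\gr^0A})_{\geq0}$, it is a presentable $\EE_n$-monoidal category, functorial in $A$.

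Let $M$ be constant and let $N$ be any $A$-module. The complexes $\Hom_A(M,N\tw{-w})$ form a complete filtration, with
\begin{equation}\label{grhom}
\gr^w\simeq\Hom_{\gr^0A}(\gr^0M,\gr^wN).
\end{equation}
In particular, if $N$ has weights $\geq0$, then
\begin{equation}\label{stab}
\Hom_A(M,N)\simeq\Hom_A(M,N\tw c)\qquad(c\geq0).
\end{equation}

\subsection{Two families of charts}

The next lemma is the only place where the stabilizers are required to be affine. The stratification argument is of the kind used for Tannaka duality in \cite{hr}.

\begin{lem}\label{aff}
Let $f:T=\Spec A\to X$ be in $\dAff/X$.
\begin{enumerate}
\item The category of $f_*\OO_T$-modules in $\QC(X)$ is equivalent to $\Mod_A$, as a symmetric monoidal category.
\item Under this equivalence, the cotangent complex of $f_*\OO_T$ internal to $\QC(X)$ is $\LL_{T/X}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The map $f$ is representable, quasi-compact and quasi-separated. So $f_*$ preserves colimits and satisfies base change and the projection formula \cite[\S3.4.2]{sag}. It is conservative because $\Gamma(X,f_*M)=M$. The Barr--Beck theorem gives the claim.

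(2) Pull back along an object $S\to X$ of $\dAff/X$, and put $Y=T\times_XS$ and $Z=T\times S$. By the transitivity triangles, it suffices to show that the cofiber $K$ of
$$\LL_{\Gamma(Y,\OO)/\OO(Z)}\longrightarrow\Gamma(Y,\LL_{Y/Z})$$
vanishes. The formation of $K$ commutes with affine base change on $Z$, and $K=0$ when $Y$ is affine. The non-empty fibers of $Y\to Z$ have as truncations torsors under stabilizer groups, so they are affine.

For a finite family $g$ in $\pi_0\OO(Z)$, let $K_g$ be the base change of $K$ to the derived zero locus of $g$. We prove $K_g=0$ by Noetherian induction on the closed set $V(g)$, which we may assume non-empty. Spreading out from a generic point gives $h$ such that $V(g)\cap D(h)$ is non-empty and $Y$ is affine over it. Affineness does not depend on the nilpotent or derived structure, so $K_g[h^{-1}]=0$. By induction $K_{(g,h)}=0$, so $h$ acts invertibly on $K_g$. Hence $K_g=0$. The empty family gives $K=0$.
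\end{proof}

Let $\V_X=\V\otimes_k\QC(X)$ be the category of complete filtered objects of $\QC(X)$. On commutative algebras, the functor $\gr^0$ has a left adjoint $\DR^{int}$, and $\gr\,\DR^{int}=\Sym(\LL^{int}[-1])$ \cite[1.3.8, 1.3.12]{cptvv}. These statements commute with base change, so they hold over $X$ by descent from affines. Put
$$\uB_T=\DR^{int}(f_*\OO_T),\qquad B_T=\Gamma(X,\uB_T).$$
By Lemma \ref{aff}, $\gr^wB_T\simeq\wedge^w\LL_{T/X}[-w]$.

The adjunction between $B_T$-modules in $\V$ and $\uB_T$-modules in $\V_X$ commutes with $\gr$, so it is an equivalence by Lemma \ref{aff}(1). More generally, for a commutative $B_T$-algebra $B'$, put $\uB'=\uB_T\otimes_{B_T}B'$. Extension of scalars gives a symmetric monoidal, colimit-preserving functor
$$\Phi_{B'}:\V_X\longrightarrow\Mod_{\uB'}(\V_X)\simeq\Mod_{B'},$$
natural in $T$ and $B'$. We have $\gr\,\Phi_{B_T}(E)\simeq\gr B_T\otimes_Af^*\gr E$. For the augmentation $B_T\to A$, the functor $\Phi_A$ is $f^*$.

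The Postnikov filtration $F^w=\tau_{\geq w}\OO_X$ defines a commutative algebra $\tau\OO_X$ in $\V_X$. For $U=\Spec A$ in $I$ we set
$$C_U=\Phi_{B_U}(\tau\OO_X).$$
This is a commutative $B_U$-algebra. The map $U\to X$ is flat and $\Omega^j_{U/X}=\wedge^j\LL_{U/X}$ is a vector bundle, so
\begin{equation}\label{grC}
\gr^wC_U\simeq\bigoplus_{i+j=w}\pi_iA\otimes_A\Omega^j_{U/X}[i-j].
\end{equation}
In particular $\gr^wC_U$ is $w$-truncated and $(-w)$-connective. We write $B$ and $C$ for the diagrams $U\mapsto B_U$ and $U\mapsto C_U$ on $I^{op}$.

The following lemma is a form of descent for exterior powers of the cotangent complex; compare \cite{bh}.

\begin{lem}\label{van}
Let $Y=\colim_jT_j$ be a derived Artin $1$-stack, written as a colimit of affines. Let $E,E'\in\QC(Y)$ and $w>0$. Then $\lim_j\Hom_{T_j}(E,E'\otimes\wedge^w\LL_{T_j/Y})=0$.
\end{lem}
\begin{proof}
The functor $G(T)=\Hom_T(E,E'\otimes\wedge^w\LL_{T/Y})$ is an \'etale sheaf on algebraic spaces over $Y$. So the limit depends only on $Y$, and it equals $\mathrm{Tot}\,G(V_\bullet)$ for the nerve $V_\bullet$ of a smooth atlas. By descent,
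$$G(V_j)\simeq\mathrm{Tot}_i\,\Hom_{V_j\times_YV_i}\big(E,E'\otimes\wedge^w\LL_{V_j\times_YV_i/V_i}\big).$$
For fixed $i$, the map $V_0\times_YV_i\to V_i$ has a section. So the totalization in $j$ is $\Hom_{V_i}(E,E'\otimes\wedge^w\LL_{V_i/V_i})=0$.
\end{proof}

\begin{prop}\label{desc}
The functors $\Phi$ induce equivalences
$$\QC(X)_{\geq0}\simeq Q(B)\simeq Q(C),$$
which preserve mapping complexes. The first one remains an equivalence if $B$ is indexed by $\dAff/X$ instead of $I$.
\end{prop}
\begin{proof}
The functor $\gr^0:Q(B)\to\QC(X)_{\geq0}$ is a retraction of $\Phi$. It preserves mapping complexes, by (\ref{grhom}) and Lemma \ref{van}. This proves both assertions about $B$.

For $U=\Spec A$ in $I$, the algebra $A\otimes_{B_U}C_U$ is the Postnikov filtration $\tau A$ of $A$. We claim that
$$\tau A\otimes_A-:(\Mod_A)_{\geq0}\longrightarrow Q(\tau A)$$
is an equivalence. The objects of $Q(\tau A)$ lie in $\V^+$. So the right adjoint is $F^0=|-|$, and the unit is an equivalence. The cofiber of the counit is an object $M\in Q(\tau A)$ with $F^0M=0$. If $\gr^0M$ is $r$-connective, then $\gr^wM$ is $(r+w)$-connective, so $\gr^0M\simeq F^1M[1]$ is $(r+2)$-connective. Hence $M=0$, which proves the claim.

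Thus $Q(C)\to\lim_UQ(\tau\OO(U))\simeq\QC(X)_{\geq0}$ is a retraction of $\Phi$, and it remains to see that it preserves mapping complexes. Take two objects of $Q(C)$. Their weight zero parts are complexes $E,E'$ on the truncation $t_0X=\colim_It_0U$. By (\ref{grhom}) and (\ref{grC}), the fiber of the map on $\Hom$ has a complete filtration whose layers are finite sums of shifts of
$$\lim_U\Hom_{t_0U}\big(E,E'\otimes\pi_i\OO_X\otimes\Omega^j_{t_0U/t_0X}\big),\qquad j>0.$$
These vanish by Lemma \ref{van}.
\end{proof}

\subsection{Cotangent complexes of the charts}

For a commutative $B_T$-algebra $B'$, put
$$\Lambda_{B'}=\fib\big(\LL_{B'}\to\LL^{int}_{\uB'}\big)\simeq\LL^{int}_{\uB'/B'\otimes\OO_X}[-1].$$
Here $\LL_{B'}$ is computed in $\V$, and $\LL^{int}$ in $\V_X$. The second description shows that $\Lambda_{B'}$ commutes with base change in $B'$. For $B'=A$ it is $\fib(\LL_T\to\LL_{T/X})=f^*\LL_X$. Since $\Lambda_{B_T}$ has weights $\geq0$, the graded Nakayama lemma shows that it is constant, with $\gr^0=f^*\LL_X$. As $\LL_X[1]$ is connective, Proposition \ref{desc} gives a natural equivalence
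\begin{equation}\label{lambda}
\Lambda_{B'}\simeq\Phi_{B'}(\LL_X).
\end{equation}

For a module $Z$ over $B'=B_T$ or $C_U$, write $\bar Z=\gr^0B'\otimes_{B'}Z$. We call $Z$ \emph{negligible} if $\bar Z$ has weights in $\{0,1\}$ and $|\bar Z|=0$.

\begin{lem}\label{negl}
Let $Z=\LL^{int}_{\uB'}$. If $B'=B_T$, then $Z$ is negligible. If $B'=C_U$, then $\bar Z[2]\in\V^+$ and $|\bar Z|=0$.
\end{lem}
\begin{proof}
Let $B'=B_T$. The universal property of $\DR^{int}$ gives $\Hom(Z,N)=\Hom_A(\LL_{T/X},\gr^0N)$. Hence
$$\bar Z\simeq\fib\big(\LL_{T/X}\to\LL_{T/X}\tw1\big),$$
which proves the first claim.

If $B'=C_U$, then $\uB'=\uB_U\otimes\tau\OO_X$. So $\bar Z$ is the sum of the base changes to $\pi_0A$ of $\fib(\Omega^1_{U/X}\to\Omega^1_{U/X}\tw1)$ and of $\LL_{\tau A/A}$. The first summand has both properties. The second is built from $\tau A$ by tensor products and colimits in $\V^+$. So it lies in $\V^+$, and $|\LL_{\tau A/A}|=\LL_{A/A}=0$.
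\end{proof}

The essential point of the next proposition is that the bound in (2) does not depend on $p$.

\begin{prop}\label{est}
Let $\theta:\Lambda_{B'}\to L$ be a map of $B'$-modules with cofiber $Z$, and let $K_p$ be the cofiber of $\Sym^p_{B'}(\theta[n+1])$. Let $N$ be a $B'$-module of weights $\geq0$.
\begin{enumerate}
\item If $B'=B_T$ and $Z$ is negligible, then $\Hom_{B'}(K_p,N\tw c)=0$ for $c\geq p$.
\item Suppose that $B'=C_U$, that $Z\simeq\LL^{int}_{\uB'}$, and that each $\gr^wN$ is $w$-truncated. Then $\Hom_{B'}(K_p,N\tw c)$ is $(-c-2)$-truncated for all $p\geq1$ and $c\geq0$.
\end{enumerate}
\end{prop}
\begin{proof}
In case (1), $\bar\Lambda$ and $\bar L$ have weights in $\{0,1\}$. In case (2), $\bar\Lambda[n+1]$ and $\bar L[n+1]$ lie in $\V^+$, by Lemma \ref{negl} and because $n\geq1$. In both cases their symmetric powers need no completion, and $|\bar\theta|$ is an equivalence. So $|\bar K_p|=0$.

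The module $N\tw c$ is the limit of a tower whose layers are the $\gr^0B'$-modules $(\gr^wN)\tw{w+c}$, $w\geq0$. By (\ref{pure}), $\Hom_{B'}(K_p,N\tw c)$ is the limit of a tower with layers
$$\Hom_{\gr^0B'}\big(F^{w+c+1}\bar K_p[1],\ \gr^wN\big).$$
In case (1), $\bar K_p$ has weights $\leq p$, so these vanish for $c\geq p$. In case (2), $\bar K_p\in\V^+$. The source is then $(w+c+2)$-connective and the target is $w$-truncated, so each layer is $(-c-2)$-truncated. Limits preserve this property.
\end{proof}

\subsection{Shifted polyvectors}\label{polyv}

Let $D$ be a small diagram of commutative algebras of weights $\geq0$ in $\V$. Every small $\infty$-category is a localization of an ordinary category, so we may assume that the index category is ordinary. This changes neither limits nor mapping spaces of diagrams. Recall that maps between two diagrams $F,G$ form the limit of the $\Map(F_i,G_j)$ over the twisted arrows $i\to j$.

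View $D$ as a diagram of $\PP_{n+1}$-algebras with zero bracket. Choose a cell resolution $\widetilde D$ in diagrams of strictly filtered $\PP_{n+1}$-algebras, with cells of weights $\geq0$, which is homogeneous for the grading of $\PP_{n+1}$ by the number of brackets. Let $F^{-c}\der_p(D)$ be the complex of derivations $\widetilde D\to\widetilde D\tw c$ of the diagram which lower this number by $p-1$. The complexes
$$F^{-c}\der(D)=\prod_{p\geq1}F^{-c}\der_p(D)$$
form a filtered dg-Lie algebra acting on $\widetilde D$. Since $D$ has bracket degree $0$, the complex $F^{-c}\der(D)$ computes all derived $\PP_{n+1}$-derivations $D\to D\tw c$. For algebras over a diagram $K$ there is a relative version $\der(D/K)$.

We use the following theorem of Calaque and Willwacher \cite[Theorems 1 and 2]{cw}. For algebras in the model categories of \cite[\S1.1]{cptvv}, which include diagrams of graded mixed $K$-modules, it is the comparison of the strict and operadic Poisson centers in \cite[\S3]{ms}.

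\begin{thm}[\cite{cw,ms}]\label{hkr}
The graded Lie algebra $\bigoplus_p\der_p(D/K)$ is equivalent to the Schouten algebra of $(n+1)$-shifted multiderivations, of positive arity, of a fibrant and cofibrant commutative model of $D$ over $K$. In particular
$$F^{-c}\der_p(D/K)\simeq\Hom_D\big(\Sym^p_D(\LL_{D/K}[n+1]),D\tw c\big)[n+1].$$
This equivalence is the Hochschild--Kostant--Rosenberg map, which is natural in the algebra and in the coefficient module.
\end{thm}

These references use non-unital derivations. With unital coefficients this makes no difference, because adjoining a new unit replaces $D$ by $K\times D$.

\begin{prop}\label{prod}
There are equivalences
$$|\der_p(C)|\simeq\Hom_X\big(\Sym^p(\LL_X[n+1]),\OO_X\big)[n+1],$$
and the map of dg-Lie algebras $|\der(C)|\to\prod_p|\der_p(C)|$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
Restriction along $\Lambda_C\to\LL_C$ gives
$$F^{-c}\der_p(C)\longrightarrow\Hom_C\big(\Sym^p(\Lambda_C[n+1]),C\tw c\big)[n+1].$$
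By (\ref{lambda}), (\ref{stab}) and Proposition \ref{desc}, the target is the complex of the statement for every $c\geq0$. The fiber is a limit of complexes $\Hom_{C_U}(K_p,C_{U'}\tw c)[n+1]$. By (\ref{grC}) and Proposition \ref{est}(2), it is $(n-c-1)$-truncated. This bound is independent of $p$, so it survives the product over $p$. Now let $c\to\infty$.
\end{proof}

\begin{df}
We put $\pol(X,n)=\prod_{p\geq1}|\der_p(C)|$.
\end{df}

The next proposition, proved in the Appendix, identifies this Lie algebra with the one used in \cite[3.1.1]{cptvv} to define shifted Poisson structures.

\begin{prop}\label{comp}
If $X$ is locally of finite presentation, then $\bigoplus_p|\der_p(C)|$ is equivalent, as a graded dg-Lie algebra, to the part of weight $\geq1$ of $\mathbf{Pol}(X,n+1)[n+1]$.
\end{prop}

\section{Quantization and dequantization}

\subsection{The quantization map}

Write $\der=\der(C)$. For $R\in\Art$ and $c\geq1$, let $R_c$ be $R$ with the filtration $F^w=\m^{\lceil w/c\rceil}$ for $w>0$ and $F^w=R$ for $w\leq0$. There are filtered algebra maps $R\to R_c\to R_{c+1}\to k$. Let $\m_c$ be the augmentation ideal of $R_c$, and consider the nilpotent dg-Lie algebras
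$$\der(R,c)=F^0(\der\otimes\m_c).$$
Their colimit over $c$ is $|\der|\otimes\m$. So Proposition \ref{prod} gives
\begin{equation}\label{colim}
\colim_c\,\MC(\der(R,c))\simeq\MC(\pol(X,n)\otimes\m).
\end{equation}

A Maurer--Cartan element $\gamma\in\der(R,c)$ defines a diagram
$$C^\gamma=(\widetilde C\otimes R_c,\ d+\gamma)$$
of filtered $\PP_{n+1}$-algebras over $R_c$. The powers of $\m$ give it a finite filtration with layers $C\otimes(\m^s/\m^{s+1})\tw{cs}$. Hence $C^\gamma$ is complete and of weights $\geq0$, each $\gr^wC^\gamma$ is bounded below, and $\gr^0C^\gamma\simeq\gr^0C$. The $\gr R_c$-module $\gr C^\gamma$ has the exhaustive filtration $\gr^{\leq w}\widetilde C\otimes\gr R_c$, whose layers are free. So $C^\gamma\otimes_{R_c}k\simeq C$ in the derived sense.

Using the formality equivalence, we regard $C^\gamma$ as a diagram of $\EE_{n+1}$-algebras over $R_c$. Then $Q(C^\gamma)$ is $\EE_n$-monoidal, and it is linear over connective $R$-modules through $R\to R_c$.

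\begin{prop}\label{flat}
The functor $Q(C^\gamma)\otimes_Rk\to Q(C)$ is an equivalence.
\end{prop}
\begin{proof}
The source is the category of $k$-modules in $Q(C^\gamma)$. Its formation commutes with limits, so we may fix $U\in I$ and put $A=C^\gamma_U$. A module over $A\otimes_Rk$ is constant if and only if it is constant over $A$. So we must show that
$$Q(A\otimes_{R_c}S)\longrightarrow Q(A\otimes_{R_c}k),\qquad S=R_c\otimes_Rk,$$
is an equivalence. Note that $S\to k$ is an equivalence on $F^0$, but not in general a filtered equivalence.

\smallskip
\emph{Step 1: a tower for $S$.} Give filtered complexes the t-structure in which each $F^w$ is truncated separately. The augmentation ideal of $S$ is connective, with finite-dimensional homotopy groups, and its $F^w$ vanishes outside a finite range $1\leq w\leq w_0$. Its homotopy objects are therefore $\pi_0S$-modules of finite length. The transition maps and the augmentation ideal act nilpotently on them. So their simple subquotients are among the objects
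$$J_w=\mathrm{cofib}(k\tw{w-1}\to k\tw w),\qquad w\geq1,$$
with $S$ acting through $k$. Refine the Postnikov tower of $S$ by composition series. By \cite[7.4.1.26]{ha} we obtain a tower $S\to\cdots\to S_1\to S_0=k$ with
$$S_i\simeq S_{i-1}\times_{k\oplus J}k,\qquad J=J_w[s+1],$$
where $w\geq1$ and $s\geq0$ depend on $i$. The connectivity of $S\to S_i$ tends to infinity.

\smallskip
\emph{Step 2: $Q(A\otimes_{R_c}-)$ preserves these pullbacks and the limit of the tower.} Write either limit diagram, tensored with $A$, as $A'\to A'_j$. Connective modules over $\gr^0A'$ form the limit of the categories of connective modules over the $\gr^0A'_j$. For the pullback this is \cite[16.2.0.2]{sag}. For the tower it holds because truncated connective modules depend only on a truncation of the ring. Moreover, for every connective $\gr^0A'$-module $E$,
$$\gr A'\otimes_{\gr^0A'}E\simeq\lim_j\,\gr A'_j\otimes_{\gr^0A'}E.$$
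For the tower this uses that each $\gr^wA$ is bounded below. It follows that the limit $M$ of a compatible family $M_j\in Q(A'_j)$ is constant, with $\gr^0M=\lim\gr^0M_j$ connective. The unit and counit of the resulting adjunction are maps of constant modules and are equivalences on $\gr^0$. So they are equivalences.

\smallskip
\emph{Step 3: $Q(C_U)\to Q(C_U\otimes(k\oplus J))$ is an equivalence.} By (\ref{stab}), $\Hom_{C_U}(M,M'\otimes J)=0$ for constant $M$ and $M'$. This gives full faithfulness. Let $M_1$ be an object of the target, with reduction $M\in Q(C_U)$. As a $C_U$-module, $M_1$ is an extension of $M$ by $M\otimes J$. It splits by the same vanishing, and a splitting induces $M\otimes(k\oplus J)\simeq M_1$.

\smallskip
By Steps 2 and 3, every functor $Q(A\otimes_{R_c}S_i)\to Q(A\otimes_{R_c}S_{i-1})$ is an equivalence. Passing to the limit proves the proposition.
\end{proof}

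\begin{df}
The \emph{quantization} $\QC(X,\gamma)$ is the stabilization of $Q(C^\gamma)$.
\end{df}

By Propositions \ref{flat} and \ref{desc} and right completeness, $\QC(X,\gamma)$ is a point of $\Def_n(X)(R)$.

To obtain a map of spaces, we model $\MC(\mathfrak n)$ by Hinich's simplicial Deligne groupoid \cite{hi}. Its objects are the Maurer--Cartan elements. Its morphisms in simplicial degree $r$ are the elements of $\exp((\mathfrak n\otimes\Omega^*(\Delta^r))^0)$ carrying one to the other. For $\mathfrak n=\der(R,c)$, these exponentials act as isomorphisms between the algebras $C^\gamma\otimes\Omega^*(\Delta^r)$, equal to the identity modulo $\m$. So $\gamma\mapsto(C^\gamma\to\widetilde C)$ is a simplicial functor, and it is strictly functorial in $(R,c)$. By Lemma \ref{nak}(1), each map $(R,c)\to(R',c')$ induces an equivalence $\QC(X,\gamma)\otimes_RR'\simeq\QC(X,\gamma')$, where $\gamma'$ is the image of $\gamma$. Using (\ref{colim}), we obtain the \emph{quantization map}
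$$q_R:\MC(\pol(X,n)\otimes\m)\longrightarrow\Def_n(X)(R),$$
natural in $R\in\Art$.

\subsection{The classification theorem}

\begin{thm}\label{main}
The quantization map $q_R$ is an equivalence for every $R\in\Art$.
\end{thm}

The proof is given in \S\ref{proofmain}. We first deduce the statement for perfect complexes. Let $\hbar$ have cohomological degree $-2e$ with $e\geq0$, and put $R^{(r)}=k[\hbar]/\hbar^r$. A \emph{formal deformation} of $\Perf(X)$ is a compatible system of deformations over the $R^{(r)}$, as small, stable, idempotent complete $\EE_n$-monoidal categories.

\begin{cor}\label{perf}
Suppose that $X$ is quasi-compact and $\QC(X)=\mathsf{Ind}\,\Perf(X)$. Then the space of formal $\EE_n$-monoidal deformations of $\Perf(X)$ is equivalent to
$$\MC(\hbar\,\pol(X,n)[\![\hbar]\!])=\lim_r\MC(\pol(X,n)\otimes\hbar R^{(r)}).$$
\end{cor}

The hypothesis holds, for instance, for the quotient of a quasi-projective derived scheme by a linear action of an affine algebraic group \cite{bfn}. The construction of generators below is modeled on those of \cite{lv,bkp}.

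\medskip
\begin{proof}
Let $(\D_r)$ be a compatible system of deformations of $\QC(X)$. An object $M\in\D_r$ is compact if and only if $i^*M$ is compact. Indeed, $i_*$ preserves colimits, and $\Hom(M,-)$ is a finite extension of shifts of $\Hom(i^*M,i^*-)$. So the compact objects contain the unit and are stable under tensor products. The functor $\mathsf{Ind}$ therefore identifies deformations of $\Perf(X)$ with compactly generated deformations of $\QC(X)$. By Theorem \ref{main}, it remains to show that each $\D_r$ is compactly generated.

Let $K=R^{(r)}\otimes_{R^{(r+1)}}k$ and $K'=\tau_{\leq2er+1}K$. The periodic resolution of $k$, with differentials $\hbar$ and $\hbar^r$, shows that the $R^{(r)}$-module $K'$ is the cone of multiplication by $\hbar$. So $k\otimes_{R^{(r)}}K'$ has homotopy $k$ in degrees $0$ and $2e+1$, and no other homotopy. For $P\in\Perf(X)$, the $K$-module $P_r=K'\otimes_kP$ in $\D_{r+1}$ is in particular an object of $\D_r$, and there is a triangle
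$$i^*P_r\longrightarrow P\stackrel{\beta}{\longrightarrow}P[2e+2].$$
Hence $P_r$ is compact.

By left completeness, $\bigoplus_{j\geq0}P[j]\simeq\prod_{j\geq0}P[j]$. Since $P$ is compact, this forces $\mathrm{Ext}^j(P,P)=0$ for large $j$. So $\beta$ is nilpotent, and $P$ lies in the thick subcategory generated by $i^*P_r$. Now suppose that $\Hom(P_r,M)=0$ for all $P$. By compactness,
$$\Hom(i^*P_r,i^*M)\simeq\Hom(P_r,M)\otimes_{R^{(r)}}k=0.$$
So $i^*M=0$, and therefore $M=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

We will apply Corollary \ref{crit}. We first express loop spaces of spaces of monoidal functors through bar constructions. We then compute these bar constructions on a chart, and finally pass to the limit over all charts.

For an augmented commutative algebra $A$, write $\Sigma A=\mathbf 1\otimes_A\mathbf 1$ for its suspension. Spaces of maps $A\to\mathbf 1$ are pointed by the augmentation. The first lemma is a variant of the relation between loop spaces and centralizers in \cite[\S5.3.2]{ha} and \cite{fr}.

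\begin{lem}\label{loop}
Let $\mathcal S$ be a symmetric monoidal category with geometric realizations, preserved by the tensor product in each variable. For an augmented commutative algebra $A$ in $\mathcal S$ and $r\geq1$, there is a pointed monomorphism
$$\Omega\Map_{\EE_r}(A,\mathbf 1)\hookrightarrow\Map_{\EE_{r-1}}(\Sigma A,\mathbf 1),$$
natural in $A$ and in $\mathcal S$.
\end{lem}
\begin{proof}
Let $\mathcal T$ be the category of $\EE_{r-1}$-algebras in $\mathcal S$. By Dunn additivity, $\EE_r$-algebras are associative algebras in $\mathcal T$. The unit of $\mathcal T$ is its own endomorphism object, so $\Map_{\EE_r}(A,\mathbf 1)$ is the space of left $A$-module structures on $\mathbf 1\in\mathcal T$ \cite[\S4.7.1]{ha}. The unit is initial in $\mathcal T$, so it has a contractible space of automorphisms. Hence the loop space is the space of automorphisms of the $A$-module $\mathbf 1$. This is a union of components of $\Map_A(\mathbf 1,\mathbf 1)\simeq\Map_{\mathcal T}(\mathbf 1\otimes_A\mathbf 1,\mathbf 1)$.
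\end{proof}

Recall that $A\mapsto\Mod_A$ is fully faithful, from $\EE_{r+1}$-algebras to $\EE_r$-monoidal categories linear over the base, for $0\leq r\leq\infty$ \cite[\S4.8.5, 5.1.2.6]{ha}. Let $D=C_U$ and let $D'$ be a commutative $D$-algebra in $\V$. Extension of scalars, precomposed with $\Phi_D$, defines a pointed map
$$\rho:\Map_{\EE_{n+1}}(D,D')\longrightarrow\Map_{\EE_n}(\QC(X),\Mod_{D'}).$$
The target is the space of $k$-linear, colimit-preserving $\EE_n$-monoidal functors.

\begin{prop}\label{local}
There is a map $\theta:\Lambda_D\to\LL_D$ with cofiber $\LL^{int}_{\underline D}$ such that, naturally in $D'$, the map $\Omega^{n+2}\rho$ is the restriction map
$$\prod_{p\geq1}\Omega\Map_D\big(\Sym^p(\LL_D[n+1]),D'\big)\longrightarrow\prod_{p\geq1}\Omega\Map_D\big(\Sym^p(\Lambda_D[n+1]),D'\big).$$
\end{prop}
\begin{proof}
The source and target of $\rho$ are the spaces of $\V$-linear $\EE_n$-monoidal functors $\mathcal A\to\Mod_{D'}$, for $\mathcal A=\Mod_D$ and $\mathcal A=\V_X$ respectively. In both cases $\mathcal A\otimes_\V\Mod_D$ is an augmented commutative algebra in $\Mod_D$-linear presentable categories. Its augmentation is extension of scalars along $D\otimes D\to D$ in the first case, and along $D\otimes\OO_X\to\underline D$ in the second. So its suspension is $\Mod_H$, where $H$ is respectively the augmented commutative $D$-algebra
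$$H_D=D\otimes_{D\otimes D}D\qquad\mbox{or}\qquad H_X=\underline D\otimes_{D\otimes\OO_X}\underline D.$$
The functor $\Phi_D$ induces a map $H_X\to H_D$.

Extend scalars to $D'$. Apply Lemma \ref{loop} once in $\Mod_{D'}$-linear categories, use the full faithfulness of $\Mod$, and then apply the lemma $n$ times in $\Mod_{D'}$. We obtain a monomorphism
$$\Omega^{n+1}\Map_{\EE_n}(\mathcal A,\Mod_{D'})\hookrightarrow\Map_{\EE_0}(\Sigma^nH,D'),$$
whose target consists of unit-preserving $D$-linear maps. It is natural in $\mathcal A$ and $D'$, and it becomes an equivalence after one more looping.

Put $\mathrm{cot}(H)=\LL_{H/D}\otimes_HD$. Then $\Sigma^nH\simeq\Sym_D(\mathrm{cot}(H)[n])$, naturally in $H$. Indeed, the right adjoint of $\Sigma^n$ tensors the augmentation ideal with the reduced cochains of $S^n$. In characteristic $0$ these form the non-unital algebra $k[-n]$ with zero product. So the right adjoint is a trivial square-zero extension, and the formula follows by passing to left adjoints.

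Finally, $\mathrm{cot}(H_X)=\Lambda_D[1]$ and $\mathrm{cot}(H_D)=\LL_D[1]$. Let $\theta[1]$ be the map between them. The cofiber of $\V_X\otimes_\V\Mod_D\to\Mod_D\otimes_\V\Mod_D$ in augmented commutative algebras is
$$\Mod_D\otimes_{\V_X}\Mod_D\simeq\Mod_{\underline D\otimes\underline D}(\V_X).$$
Suspension preserves cofibers, so the cofiber of $H_X\to H_D$ is $\underline D\otimes_{\underline D\otimes\underline D}\underline D$. The functor $\mathrm{cot}$ also preserves cofibers, so $\theta$ has cofiber $\LL^{int}_{\underline D}$.
\end{proof}

We now finish the proof of the theorem. Let $R=k\oplus k[j]$ and $c\geq\max(j,1)$, so that $R_c=k\oplus k[j]\tw c$. Let $Y$ be the space of $k$-linear, colimit-preserving $\EE_n$-monoidal functors $\QC(X)\to\lim_U\Mod_{C_U\otimes R_c}$ lifting $\Phi_C$. Consider
\begin{equation}\label{three}
\Omega\MC(\der(R,c))\stackrel{\Omega q}{\longrightarrow}\Omega\Def_n(X)(R)\stackrel{u}{\longrightarrow}Y.
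\end{equation}
Here the base point $\QC(X,0)$ is identified with $\QC(X)\otimes R$, using Lemma \ref{nak}(1) and the $R$-linear extension
$$\Phi_R:\QC(X)\otimes R\longrightarrow\lim_U\Mod_{C_U\otimes R_c}$$
of $\Phi$. By the same lemma, the middle term of (\ref{three}) is the space of $\EE_n$-monoidal lifts $\QC(X)\to\QC(X)\otimes R$ of the identity. The map $u$ is composition with $\Phi_R$.

\smallskip
\emph{The map $u$ is a monomorphism.} Since $\QC(X)$ is the stabilization of $\QC(X)_{\geq0}$, we may restrict all functors to connective objects. A lift of the identity preserves them. So it suffices that $\Phi_C$ and $\Phi_R$ be fully faithful on connective objects. For $\Phi_C$ this is Proposition \ref{desc}. For $\Phi_R$, let $M,M'$ be connective, with reductions $E,E'$. The map $\Hom(M,M')\to\Hom(\Phi_RM,\Phi_RM')$ is an extension of the maps
$$\Hom(E,E')\to\Hom_C(\Phi E,\Phi E'),\qquad\Hom(E,E'[j])\to\Hom_C(\Phi E,\Phi E'[j]\tw c).$$
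Both are equivalences, by Proposition \ref{desc} and (\ref{stab}).

\smallskip
\emph{The composite (\ref{three}) becomes an equivalence after applying $\Omega^{n+2}$.} The Lie algebra $\der(R,c)=F^{-c}\der[j]$ is abelian, and it is the complex of derived derivations $C\to C[j]\tw c$. A loop $\xi$ acts on $C\otimes R_c$ by $\exp\xi=1+\xi$. So the first term of (\ref{three}) is the space of sections of $C\otimes R_c\to C$ in diagrams of $\PP_{n+1}$-algebras, or equivalently of $\EE_{n+1}$-algebras. By construction, the composite sends a section to extension of scalars along it, precomposed with $\Phi_C$.

The composite is therefore a limit over the twisted arrows $U'\to U$ of $I$. Its term at $U'\to U$ is the map induced by $\rho$, with $D=C_U$, on the fibers of the reduction from $D'=C_{U'}\otimes R_c$ to $D'=C_{U'}$. By Proposition \ref{local}, the $(n+2)$-fold looping of this term comes from a map of complexes whose fiber is
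$$\prod_{p\geq1}\Hom_{C_U}\big(K_p,C_{U'}\tw c\big)[j-1].$$
By (\ref{grC}) and Proposition \ref{est}(2), this fiber is $(j-c-3)$-truncated. Since $c\geq j$, the map of complexes is bijective on $\pi_i$ for all $i\geq0$. So it induces an equivalence of spaces, and so does the limit of these maps.

\smallskip
It follows that $\Omega^{n+3}\MC(\der(R,c))\to\Omega^{n+3}\Def_n(X)(R)$ is an equivalence for all large $c$. By (\ref{colim}), $\Omega^{n+3}q_{k\oplus k[j]}$ is an equivalence for every $j\geq0$. Corollary \ref{crit} now proves Theorem \ref{main}. \hfill$\Box$

\subsection{Examples and counterexamples}\label{examples}

\noindent\textbf{Classifying stacks.}
Let $G$ be any affine algebraic group, with Lie algebra $\mathfrak g$. By Theorem \ref{main}, the $\EE_n$-monoidal deformations of its derived category of representations are governed by
$$\pol(BG,n)\simeq\prod_{p\geq1}C^*\big(G,\Sym^p(\mathfrak g[-n])\big)[n+1].$$
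If $G$ is reductive and $n=2$, the cohomology lies in odd degrees, so all the operations of a minimal $L_\infty$-model vanish. The formal braided deformations are then parametrized by $\hbar\,\Sym^2(\mathfrak g)^G[\![\hbar]\!]$, in agreement with \cite{dr,ch}. The theorem applies equally to non-reductive groups, to quotients such as $[G/G]$, and to stacks which are not quasi-compact, such as the stack of $G$-bundles on a projective curve.

\medskip
\noindent\textbf{Necessity of the hypotheses.}
One would like quantization to be an equivalence for all derived Artin stacks and all $n\geq0$. This is false.

\begin{prop}\label{sharp}
In each of the following cases $X$ is of finite presentation, and $\Def_n(X)$ is not equivalent to the Maurer--Cartan functor of shifted polyvectors on $X$.
\begin{enumerate}
\item $n\geq1$ and $X=BE^\natural$, where $E^\natural$ is the universal vector extension of an elliptic curve.
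\item $n\geq1$ and $X=B^2\mathbb G_m$.
\item $n=0$ and $X=\Spec(k[x]/x^2)\times B\mu_2$.
\end{enumerate}
\end{prop}
\begin{proof}
In (1) and (2), $X=BG$ with $G=E^\natural$ or $G=B\mathbb G_m$. In both cases $\Gamma(G,\OO)\simeq k$; for $E^\natural$ this is \cite[2.4.1]{la}. Let $x:\Spec k\to X$ be the base point. Base change gives $x_*k\simeq\OO_X$. By the projection formula $x^*$ is fully faithful, and hence $\QC(X)\simeq\Mod_k$. By Lemma \ref{nak}(1), the unit $\Mod_R\to\D$ of any deformation is an equivalence, so $\Def_n(X)(R)$ is contractible. On the other hand $\Gamma(X,\mathbb T_X)$ is $k^2[1]$, respectively $k[2]$. So the Maurer--Cartan space over the dual numbers has a non-zero $\pi_2$, respectively $\pi_3$.

In (3), first order Maurer--Cartan elements are classified by $\prod_p\mathrm{Ext}^{2-p}(\wedge^p\LL_X,\OO_X)$. Only $p=1$ contributes, whether or not $p=0$ is included, and it contributes a line. So the non-trivial classes form a single orbit under the automorphisms of $k[\epsilon]/\epsilon^2$. But $\QC(X)$ is the category of modules over $k[x]/x^2\times k[x]/x^2$. One may deform either factor to $k[\epsilon,x]/(\epsilon^2,x^2-\epsilon)$ and keep the other constant. The centers of the resulting categories show that these two deformations are non-trivial and lie in different orbits.
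\end{proof}

\begin{rmk}\label{poly}
The formal parameter cannot be replaced by a polynomial one on the constant category. Take $X=B\mathbb G_m$ and $n=2$. By Theorem \ref{main}, the non-trivial first order deformations form a single orbit under rescaling of $\hbar$. So they are given by the braidings $1+\lambda ab\hbar$, $\lambda\neq0$, on characters of weights $a$ and $b$. Now consider any $k[\hbar]$-linear braided structure on $\Perf(X)\otimes k[\hbar]$ which is the standard one at $\hbar=0$, and let $L$ be the character of weight $1$. The determinant of the braiding of $L\otimes L$ is a unit of $k[\hbar]$, hence a constant. So the family is trivial to first order.
\end{rmk}

\appendix
\section{Comparison of brackets}

We prove Proposition \ref{comp}. Let $X$ be locally of finite presentation.

We first record the functoriality of $\der$. Suppose that a Lie algebra $\mathfrak l$ acts by derivations on a model $D_1$ of a diagram, and let $\widetilde D\to D_1$ be a trivial fibration with cofibrant source. Then
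$$\mathfrak l\times_{\mathrm{Der}(\widetilde D,D_1)}\mathrm{Der}(\widetilde D,\widetilde D)$$
is a Lie algebra, and its projection to $\mathfrak l$ is a quasi-isomorphism. So $\mathfrak l$ maps to $\mathrm{Der}(\widetilde D,\widetilde D)$ in the homotopy category, compatibly with filtrations and gradings. Consequently $\der$ does not depend on the model, filtered or graded mixed. Moreover, restricting a diagram, extending scalars and forgetting scalars all induce maps of graded filtered Lie algebras.

For $S\in\dAff/X_{DR}$, put $X_S=X\times_{X_{DR}}S$. Recall from \cite[\S2.4]{cptvv} the diagrams
$$\mathbb D(S)=\DR(S_{red}/S),\qquad\mathcal B_X(S)=\lim_{S'\to X_S}\mathbb D(S').$$
The algebra $\mathbf{Pol}(X,n+1)$ consists of the global sections of the Tate realization of the polyvectors of $\mathcal B_X$ over $\mathbb D$. The $p$-vectors have weights $\geq-p$, so global sections commute with Tate realization. By Theorem \ref{hkr}, the part of weight $\geq1$ of $\mathbf{Pol}(X,n+1)[n+1]$ is $\bigoplus_p|\der_p(\mathcal B_X/\mathbb D)|$.

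The object $S$ determines $f:T=S_{red}\to X$. A map $S'\to X_S$ gives $g:S'\to X$ and a map $S'_{red}\to T$ over $X$. It thus gives an algebra map $g^*f_*\OO_T\to\OO(S'_{red})$, and so a map $g^*\uB_T\to\mathbb D(S')$. Passing to the limit over $S'$ gives $B_T\to\mathcal B_X(S)$. Maps out of the absolute de Rham algebra $\DR(T)$ are determined in weight $0$, so we obtain
$$B_T\otimes_{\DR(T)}\mathbb D(S)\longrightarrow\mathcal B_X(S).$$
The associated graded of the source is $\Sym(\LL_{T/X\times S}[-1])$, and $X_S\to X\times S$ is formally \'etale. So this map is an equivalence by \cite[2.2.7]{cptvv}.

For $E\in\Perf(X)$, the same construction maps $\Phi_{\mathcal B_X}(E)$ to the $\mathcal B_X$-module attached to $E$ in \cite{cptvv}. Both modules are constant with $\gr^0=f^*E$, so they agree. Hence \cite[2.4.12(3)]{cptvv} shows that
\begin{equation}\label{sections}
\Gamma(X,E)\longrightarrow\lim F^0\Phi_D(E)
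\end{equation}
is an equivalence for $D=\mathcal B_X$.

We now have maps of graded filtered Lie algebras
$$\der(\mathcal B_X/\mathbb D)\longleftarrow\der(B/\DR)\longrightarrow\der(B)\longleftarrow\der(B\to C)\longrightarrow\der(C).$$
The second term is indexed by $\dAff/X$. The first arrow restricts along $S\mapsto S_{red}$ and extends scalars. The second restricts to $I$ and forgets scalars. The fourth term is indexed by $I^{op}\times[1]$, and the last two arrows restrict to the two ends. The map (\ref{sections}) is an equivalence for the last four diagrams too, by Proposition \ref{desc}.

For each of the five diagrams $D$, restrict along the map from $\Lambda_D$ to its absolute or relative cotangent complex. By (\ref{lambda}) and (\ref{stab}), this gives maps
$$F^{-c}\der_p\longrightarrow\lim F^0\Phi_D(E_p)\simeq\Gamma(X,E_p),\qquad E_p=\Sym^p(\mathbb T_X[-n-1])[n+1],$$
which are compatible with the four arrows. Their fibers are limits, over twisted arrows, of complexes $\Hom(K_p,N\tw c)[n+1]$ of two kinds.

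In the first kind, $K_p$ is a $B_T$-module built from $\Lambda_{B_T}\to\LL_{B_T}$ or from $\Lambda_{B_T}\to\LL_{B_T/\DR(T)}$. Both maps have negligible cofiber, by Lemma \ref{negl} applied to $X$ and to $\Spec k$. So these complexes vanish for $c\geq p$, by Proposition \ref{est}(1). In the second kind, $K_p$ is a $C_U$-module and $N=C_{U'}$. These complexes are $(n-c-1)$-truncated, by Proposition \ref{est}(2).

Letting $c\to\infty$, we find that all five complexes $|\der_p|$ map by equivalences to $\Gamma(X,E_p)$. So the four arrows become equivalences on $\bigoplus_p|\der_p|$, which proves Proposition \ref{comp}. \hfill$\Box$

\end{document}
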